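\documentclass{amsart}
\usepackage{amssymb,mathtools,enumerate}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ev}{Ev}
\DeclareMathOperator{\diag}{diag}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\mc}[1]{\mathcal #1}

\begin{document}

\title{Fourier interpolation with second and third derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cohn, Kumar, Miller, Radchenko and Viazovska asked whether, for $k>2$, a radial Schwartz function on $\R^d$ can be reconstructed from its derivatives of order less than $k$, and those of its Fourier transform, at the radii $\sqrt{kn}$. We prove such a formula on the full radial Schwartz space for $k=3$ in every even dimension $d\geq 24$, and for $k=4$ in every dimension $d\geq 53$. In the lower dimensions (even ones if $k=3$) the formula holds after adding at most finitely many nodes. The main step is a polynomial growth bound, obtained by showing that the functional equations behind the problem have non-expanding cusp monodromy, although their group is not discrete.
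\end{abstract}
\maketitle

\section{Introduction}

In the last ten years, formulas that rebuild a function from discrete samples of itself and of its Fourier transform have become a subject of their own.

Radchenko and Viazovska \cite{RV} found such a formula for even Schwartz functions on the line, with samples at the points $\sqrt n$. See \cite{BRS,Stoller} for higher dimensions. Cohn, Kumar, Miller, Radchenko and Viazovska \cite[Theorem~1.7]{CKMRV} proved a formula in dimensions $8$ and $24$ that uses values and first derivatives at the radii $\sqrt{2n}$, and they used it to prove the universal optimality of the $E_8$ and Leech lattices. They asked whether the pattern continues to higher derivatives \cite[Open Problem~7.1]{CKMRV}.

To make the question precise, let $\mc S$ be the space of radial Schwartz functions on~$\R^d$, let $\widehat f(\xi)=\int f(x)e^{-2\pi i\langle x,\xi\rangle}dx$, and let $f^{(j)}(r)$ be the $j$-th radial derivative at radius $r$. One seeks $a_{j,n},\tilde a_{j,n}\in\mc S$ such that
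\begin{equation}\label{formula}
f=\sum_{n\geq1}\sum_{j=0}^{k-1}\Big(f^{(j)}\big(\sqrt{kn}\big)\,a_{j,n}+\widehat f^{(j)}\big(\sqrt{kn}\big)\,\tilde a_{j,n}\Big)\qquad\text{for all } f\in\mc S,
\end{equation}
possibly with further terms for $n=0$.

We know of no published formula of this kind with $k\geq3$. Talebizadeh Sardari \cite{Sardari} obtained formulas with higher derivatives in the plane, but for other nodes and a restricted class of functions. The formulas of Kulikov, Nazarov and Sodin \cite{KNS} need nodes strictly denser than $\sqrt n$, whereas the nodes in \eqref{formula}, counted with multiplicity, have exactly that density. Our first main result is the following.

\begin{thmA}
Suppose that $k=3$ and $d\geq24$ is even, or that $k=4$ and $d\geq53$. Then there exist $a_{j,n},\tilde a_{j,n}\in\mc S$ for which \eqref{formula} holds, with absolute convergence in every Schwartz seminorm.
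\end{thmA}

As in \cite{RV,CKMRV}, testing \eqref{formula} on Gaussians leads to functional equations on the upper half-plane $\h$. They read
\begin{equation}\label{FE}
(T-1)^kF=0,\qquad F-SF=h,
\end{equation}
where
\[
TF(\tau)\coloneqq F\big(\tau+\tfrac2k\big),\qquad SF(\tau)\coloneqq\lambda\,\tau^{-w}F(-1/\tau),\qquad \lambda^2=e^{\pi i w},
\]
and $w=d/2$. One needs holomorphic solutions of polynomial growth. For $k\leq2$ they are built from modular forms. For $k\geq3$ the maps $\tau\mapsto\tau+2/k$ and $\tau\mapsto-1/\tau$ generate a group that is not discrete.

We follow instead the idea by which Fedosova and Pohl \cite{FP_eis,FP_szf} proved convergence of Eisenstein series with a non-unitary twist $\chi$. Winding $m$ times around a cusp costs a factor $\|\chi(p)^m\|$. If $\chi$ has \emph{non-expanding cusp monodromy}, that is, if the eigenvalues of $\chi(p)$ have modulus $1$ for parabolic $p$, then this factor is polynomial in $m$ and is paid for by the length of the excursion. The result is a polynomial bound on $\chi$, and hence convergence for large values of the spectral parameter.

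For \eqref{FE} there is no finite-dimensional representation. Each turn around the cusp~$1$ creates new terms, and these return to the same cusp at a fixed fraction of the depth. Term by term, $m$ turns can only be bounded by $\exp(c\log^2m)$, which is too large for the Schwartz space. We show that the returning terms telescope, so that the monodromy is a root of unity up to controllable errors (Proposition~\ref{prop:mono}). This gives an analogue of \cite[Theorem~B]{FP_eis}. For $\tau=x+iy\in\h$ put
\[
\varrho(\tau)\coloneqq\frac{1+|\tau|^2}{y},\qquad \|F\|_N\coloneqq\sup_{\tau\in\h}\frac{y^{w/2}|F(\tau)|}{\varrho(\tau)^N},\qquad \mc F\coloneqq\{|x|<1,\ |\tau|>1\}.
\]

\begin{thmB}
Suppose that $k=3$ and $w\in\Z$, or that $k=4$ and $w\in\frac12\Z$. For $N\geq0$ let
\[
N'\coloneqq\begin{cases}\max(N+2,\,9/2)&\text{if $k=3$,}\\ \max(N+8,\,12)&\text{if $k=4$.}\end{cases}
\]
Then there is $C_N>0$ such that all measurable $F,h$ satisfying \eqref{FE} obey
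\[
\|F\|_{N'}\leq C_N\big(\|h\|_N+\|1_{\mc F}F\|_N\big).
\]
\end{thmB}

The exponent $N'$ does not depend on $w$. Hence the Bergman projection converges for large $w$, and it turns measurable solutions into holomorphic ones. For discrete groups, growth estimates of this type go back to Eichler \cite{Eichler}, and convergence in large weight is used in a similar way by Knopp \cite{Knopp} and Stoller \cite{Stoller}.

Theorem~A also has a consequence for functions that are not radial.

\begin{corC}
Let $k$ and $d$ be as in Theorem~A, and let $f$ be any Schwartz function on $\R^d$. If $f$ and $\widehat f$ vanish to order $k$ on all spheres $|x|=\sqrt{kn}$, $n\geq1$, then $f=0$.
\end{corC}

Our second main result, Theorem~\ref{thm:fredholm}, covers all even $d$ for $k=3$ and all $d$ for $k=4$. It shows that \eqref{formula} holds after adding at most finitely many nodes, and that the samples can be prescribed freely apart from finitely many linear conditions. We do not decide whether extra nodes are needed below the thresholds of Theorem~A. We also do not treat $k=3$ with odd $d$, or $k\geq5$.

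Section~\ref{sec:prelims} fixes notation, and Section~\ref{sec:B} proves Theorem~B. Section~\ref{sec:fredholm} contains Theorem~\ref{thm:fredholm}. Theorem~A and Corollary~C are deduced in Section~\ref{sec:A}.

\section{Preliminaries and notation}\label{sec:prelims}

Throughout, $k$ and $w$ are as in Theorem~B, and powers use the principal branch. Thus $S^2=1$ and $\lambda^8=1$, and $\lambda^4=1$ if $k=3$. These assumptions are preserved if $w$ is replaced by $w-2$ and $\lambda$ is kept.

\subsection{Moderate growth}
Functions are identified if they agree almost everywhere, and suprema are essential suprema. We write $|F|_*(\tau)\coloneqq y^{w/2}|F(\tau)|$, and $A\ll B$ means $|A|\leq CB$.

We have $\varrho(\tau)=2\cosh d_\h(i,\tau)$, where $d_\h$ is the hyperbolic distance. The function $\varrho$ dominates $|\tau|$ and $1/y$, and it is invariant under $\tau\mapsto-1/\tau$ and $\tau\mapsto-\bar\tau$. For $a\in\R$,
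\begin{equation}\label{rho}
\varrho(a-1/t)=\frac{|t|^2+|at-1|^2}{\Ima t}.
\end{equation}

Let $\mc M_w^N$ be the Banach space with norm $\|\cdot\|_N$. The elements of $\mc M_w\coloneqq\bigcup_N\mc M_w^N$ are called \emph{moderate}. A linear map between such increasing unions of Banach spaces is \emph{bounded} if it maps each step continuously into some step. A solution of \eqref{FE} with $h=0$ is called \emph{homogeneous}, and $\mc A_w$ is the space of moderate homogeneous solutions.

\subsection{Periodization}
We use a variant of the periodization in \cite[Section~5]{FP_eis}.

\begin{lemma}\label{lem:per}
Let $\ell>0$ and $DF(\tau)\coloneqq F(\tau+\ell)-F(\tau)$. If $F\in\mc M_w$ and $D^mF=0$, then
\[
F=\sum_{j<m}\binom{\tau/\ell}{j}F_j
\]
with unique $\ell$-periodic functions $F_j$, and the maps $F\mapsto F_j$ are bounded. If $F$ is holomorphic, then $F=\sum_{n\geq0}p_n(\tau)e^{2\pi in\tau/\ell}$ with polynomials $p_n$ of degree less than $m$. Their coefficients are $\ll\|F\|_N(1+n)^{N_1}$, with $N_1$ independent of $F$.
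\end{lemma}

\begin{proof}
Put $F_j\coloneqq\sum_{i<m}\binom{-\tau/\ell}{i}D^{i+j}F$. Pascal's rule gives periodicity, and Vandermonde's identity gives the expansion. Uniqueness follows by restricting to the sets $\tau+\ell\Z$. A moderate periodic holomorphic function has no Fourier coefficients of negative index, and the $n$-th coefficient is estimated by integrating at height $1/(1+n)$.
\end{proof}

We call $p_0$ the \emph{constant term} of $F$.

\subsection{Extrapolation}
Let $\Sigma\coloneqq\{|x|<1\}\subseteq\h$. The equation $(T-1)^kF=0$ says that $F$ is a polynomial of degree less than $k$ on each progression $\tau+\frac2k\Z$. If $\tau\notin\Sigma$ and $\tau_1,\dots,\tau_k$ are the points of this progression in $\Sigma$, then Lagrange's formula gives
\begin{equation}\label{lagrange}
F(\tau)=\sum_{i=1}^k\ell_i(x)F(\tau_i),\qquad \varrho(\tau_i)\leq\varrho(\tau).
\end{equation}
For $k=3$ we have $\sum|\ell_i(x)|=2n^2+4n+1$ if $2n+1<3|x|<2n+3$. For $k=4$ we have $\sum|\ell_i(x)|\leq11(1+|x|)^3$.

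\subsection{Invariant operators}
The operator $L\coloneqq y^2\partial_{\bar\tau}$, taken in the sense of distributions, lowers the weight from $w$ to $w-2$. Fix a smooth function $\eta$ on $[0,\infty)$ that equals $1$ near $0$ and vanishes on $[1,\infty)$. With $dA$ denoting Lebesgue measure, put
\[
Q\omega(\tau)\coloneqq\frac1\pi\int_\h\frac{\eta(d_\h(\tau,z))}{\tau-z}\Big(\frac{z-\bar z}{\tau-\bar z}\Big)^{w-1}\omega(z)\,\frac{dA(z)}{(\Ima z)^2}.
\]
Both $L$ and $Q$ intertwine the usual actions of M\"obius maps in weights $w$ and $w-2$. In particular they commute with $S$ and $T$. Since $\partial_{\bar\tau}(\pi\tau)^{-1}=\delta_0$, the operators
\[
K\coloneqq1-QL,\qquad K'\coloneqq1-LQ
\]
have smooth invariant kernels supported in $d_\h(\tau,z)\leq1$. Hence $Q$, $K$, $K'$ and $LK=K'L$ are bounded, and $K$ fixes holomorphic functions. Invariance under affine maps gives
\begin{equation}\label{smooth}
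|\partial_x^iKF|_*(\tau)\ll_i y^{-i}\sup_{d_\h(\tau,z)\leq1}|F|_*(z),
\end{equation}
and likewise for $K'$. By the Arzel\`a--Ascoli theorem, $K'\colon\mc M_{w-2}^N\to\mc M_{w-2}^{N+1}$ is compact.

\section{Proof of Theorem~B}\label{sec:B}

We first show that $\mc F$ serves as a fundamental domain for \eqref{FE} (Lemma~\ref{lem:exist}). Then we study the monodromy at the cusp $1$ (Proposition~\ref{prop:mono}) and the region away from the cusps (Lemma~\ref{lem:bulk}).

\begin{lemma}\label{lem:exist}
Let $h$ be measurable with $Sh=-h$, and let $\phi$ be measurable on $\mc F$. Then \eqref{FE} has a unique solution with $F=\phi$ on $\mc F$. For every $X$, the restriction of $F$ to $\{\varrho\leq X\}$ depends only on the restrictions of $h$ and $\phi$ to this set, and it does so linearly and continuously in the supremum norm.
\end{lemma}

\begin{proof}
We discard the null set formed by the orbits of $\partial\mc F$. Any solution obeys three rules: $F=\phi$ on $\mc F$, $F=h+SF$ on $\{|\tau|<1\}$, and \eqref{lagrange} outside $\Sigma$. None of them increases $\varrho$ or decreases the imaginary part.

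Start at a point with $\varrho\leq X$. If the second rule leads to a point $\tau'\notin\mc F$, then $|\Rea\tau'|>1$, so the imaginary part has been multiplied by $|\tau'|^2\geq1+X^{-2}$. The second rule applies only at heights below $1$. Hence the recursion ends after a number of steps bounded in terms of $X$, and it defines a function with the stated properties. This function satisfies $(T-1)^kF=0$, and it satisfies $F-SF=h$ for $|\tau|<1$. Applying $S$ gives the same equation for $|\tau|>1$.
\end{proof}

Let $F$ solve \eqref{FE}. For $a\in1+\frac2k\Z$ and $t\in\h$ put
\[
u_a(t)\coloneqq t^{-w}F(a-1/t),\qquad h_a(t)\coloneqq t^{-w}h(a-1/t).
\]
Then $|u_a|_*(t)=|F|_*(a-1/t)$. Let $b\coloneqq3$ if $k=3$, and $b\coloneqq2$ if $k=4$. Define
\[
su(t)\coloneqq u(t-1),\qquad Vu(t)\coloneqq b^{-w}u(t/b^2),
\]
so that $Vs=s^{b^2}V$ and $|Vu|_*(t)=|u|_*(t/b^2)$.

If $\tau=a-1/t$ with $a\neq0$, and $t'=a^2t-a$, then $-1/\tau=-1/a-1/t'$ and $t\tau=t'/a$. Moreover, $\arg t+\arg\tau$ equals $\arg t'$ for $a>0$ and $\arg t'+\pi$ for $a<0$. The second equation in \eqref{FE} therefore gives
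\begin{equation}\label{Srel}
\begin{gathered}
u_1=\lambda su_{-1}+h_1,\\
u_{1/b}=\lambda s^bVu_{-b}+h_{1/b},\qquad u_{-1/b}=\bar\lambda s^{-b}Vu_b+h_{-1/b}.
\end{gathered}
\end{equation}
By the first equation, $u_a$ is a polynomial in $a$ of degree less than $k$. Put $v\coloneqq u_{-1/b}+(-1)^ku_{1/b}$. For $k=3$ we get
\begin{equation}\label{T3}
u_{-1}=u_1+3v,\qquad u_{-3}=u_3+9v,\qquad u_3=6u_{-1/3}-15u_{1/3}+10u_1,
\end{equation}
and for $k=4$ we get
\begin{equation}\label{T4}
\begin{gathered}
u_{-1}=-u_1+4v-6u_0,\qquad u_{-2}=-u_2+16v-30u_0,\\
u_2=-4u_{-1/2}+15u_0-20u_{1/2}+10u_1.
\end{gathered}
\end{equation}

Set
\[
\mu\coloneqq(-1)^{k+1}\lambda,\qquad \sigma\coloneqq\mu s,\qquad U\coloneqq(u_{-1/b},u_{1/b},u_1)^\top.
\]
A \emph{term of level $j$} is an expression $s^nV^ju$, where $u$ is a component of $U$. An \emph{external term of level $j$} is an expression $s^nV^je$, where $e$ is one of $h_1$, $h_{\pm1/b}$ or, if $k=4$, $u_0$. We call $|n|$ the \emph{shift} of the term. The \emph{size} of a linear combination of terms is the sum of the absolute values of its coefficients.

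We say that we are in the \emph{resonant case} if $k=3$, or if $k=4$ and $\mu=1$. In that case we define
\[
u^\sharp\coloneqq
\begin{cases}
\displaystyle u_1-3\lambda^2\sum_{n=-2}^3\sigma^nVu_3+9\lambda^2\sum_{n=-5}^3\sigma^nVu_1&\text{if $k=3$,}\\[4mm]
\displaystyle u_1-4\sum_{n=-1}^2\sigma^nV(u_2-4u_1)&\text{if $k=4$.}
\end{cases}
\]

\begin{prop}\label{prop:mono}
\begin{enumerate}[{\rm (i)}]
\item In the resonant case, $(1-\sigma)u^\sharp$ is a fixed linear combination of external terms of levels $0$ and $1$.
\item Let $k=4$ and $J\geq2$. Then
\[
(1-\sigma)(u_1-W_1-\dots-W_J)=Z_1+Z_2.
\]
Here $W_j$ is a combination of terms of level $j$ and has size at most $10^{4j}$. Further, $Z_1$ is a combination of terms of level $J$, and $Z_2$ is a combination of external terms of levels at most $J$. Both have size at most $10^{4J}$. All shifts are at most $2\cdot4^J$.
\end{enumerate}
\end{prop}

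\begin{proof}
We write $\equiv$ for equality up to external terms.

(i) Let $k=3$. Then $(\sigma^{-1}-1)u_1\equiv3v$, and hence $3Vv\equiv(\sigma^{-9}-1)Vu_1$. Since $\lambda^4=1$, we have $\bar\lambda s^{-3}=\lambda^2\sigma^{-3}$ and $\lambda s^3=\lambda^2\sigma^3$. This is where we need $w\in\Z$. Now \eqref{Srel} and \eqref{T3} give $v\equiv\lambda^2(\sigma^{-3}-\sigma^3)Vu_3-9\lambda^2\sigma^3Vv$. Thus
\[
(\sigma^{-1}-1)u_1\equiv3\lambda^2(\sigma^{-3}-\sigma^3)Vu_3-9\lambda^2(\sigma^{-6}-\sigma^3)Vu_1,
\]
which says that $(\sigma^{-1}-1)u^\sharp\equiv0$.

Let $k=4$ and $\mu=1$, so that $\lambda=-1$ and $\sigma=s$. Then $(s^{-1}-1)u_1\equiv-4v$ and $v\equiv-(s^{-2}-s^2)Vu_2-16s^2Vv$. In the same way we obtain
\[
(s^{-1}-1)u_1\equiv4(s^{-2}-s^2)V(u_2-4u_1).
\]

(ii) If $\mu=1$, the identity just proved has the required form, with $W_1$ of size $480$, with $Z_2$ of size less than $10^3$, and with the other combinations equal to zero.

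Let $\mu\neq1$. By \eqref{Srel} and \eqref{T4},
\begin{equation}\label{system}
\diag(1,1,1-\sigma)\,U\equiv M(s)VU,
\end{equation}
where $M$ is a matrix of Laurent polynomials. Its rows have sizes at most $34$, $66$ and $400$. The external terms in each row have levels $0$ and $1$ and total size at most $400$. All shifts are at most $3$.

Apply $V^j$ with $j\geq1$, which turns $s$ into $s^{4^j}$. In the terms that are not external, replace each power $s^n$ by the number $\bar\mu^n$. The error $s^n-\bar\mu^n$ is $1-\sigma$ times a Laurent polynomial of size $|n|$. The third diagonal entry becomes $1-\mu^{1-4^j}$. An odd power of a nontrivial eighth root of unity is nontrivial, so this entry has modulus at least $2/3$. Dividing by it, we obtain
\begin{equation}\label{step}
V^jU\equiv A_jV^{j+1}U+(1-\sigma)\big(B_j(s)V^jU+B_j'(s)V^{j+1}U\big)
\end{equation}
with a constant matrix $A_j$. The rows of $A_j$, $B_j$ and $B_j'$ have sizes at most $600$, $\frac32\cdot4^j$ and $1800\cdot4^j$. The external terms in each row have size at most $600$, and all shifts are at most $3\cdot4^j$.

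Insert \eqref{step} for $j=1,\dots,J-1$ successively into the last row of \eqref{system}. This gives the claimed identity, where $W_j$ has size at most $\frac94\cdot2400^j$, where $Z_1$ and $Z_2$ have size at most $2\cdot600^J$, and where all shifts are at most $3+3\cdot4^{J-1}$.
\end{proof}

From now on let
\[
(\nu,x_0,R_0)\coloneqq\begin{cases}(9/2,\ 1.1,\ 10)&\text{if $k=3$,}\\ (12,\ 1.0025,\ 400)&\text{if $k=4$.}\end{cases}
\]

\begin{lemma}\label{lem:bulk}
If $|x|\geq x_0$, $y\leq1$ and $\varrho(\tau)$ is sufficiently large, then in \eqref{lagrange}
\[
\sum_i|\ell_i(x)|\Big(\frac{\varrho(\tau_i)}{\varrho(\tau)}\Big)^{\nu}\leq0.995.
\]
\end{lemma}

\begin{proof}
The sum tends to $0$ as $|x|\to\infty$. If $x$ stays bounded and $\varrho(\tau)\to\infty$, then $y\to0$. It therefore suffices to bound the sum by $0.993$ with the ratios replaced by $(1+x_i^2)/(1+x^2)$, where $x_i=\Rea\tau_i$. We may assume that $x>0$. By convexity, an inequality $1+(x-a)^2\leq c(1+x^2)$ with $c<1$ holds on an interval if it holds at the endpoints.

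Let $k=3$. For $1.1\leq x<5/3$ the points $x-\frac23$, $x-\frac43$, $x-2$ have weights $3,3,1$ and ratios at most $0.54$, $0.54$, $0.82$. The sum is less than $0.8$. For $2n+1<3x<2n+3$ with $n\geq2$ the sum is at most
\[
(2n^2+4n+1)\Big(\frac9{2n^2+2n+5}\Big)^{9/2}\leq17\Big(\frac9{17}\Big)^{9/2}<0.98.
\]

Let $k=4$. For $1.0025\leq x<3/2$ the points $x-\frac12$, $x-1$, $x-\frac32$ have weights $4,6,4$ and ratios at most $5/8$. The point $x-2$ has weight $1$ and ratio at most $0.9951$. The sum is at most $14(5/8)^{12}+0.9951^{12}<0.993$. For $x\geq3/2$ it is at most $11(1+x)^3\big(2/(1+x^2)\big)^{12}<0.6$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Suppose that $\|h\|_N+\|1_{\mc F}F\|_N\leq1$. We show that every $\tau$ outside a fixed compact set satisfies an inequality
\begin{equation}\label{goal}
|F|_*(\tau)\leq\sum_ic_i|F|_*(\tau_i)+C\varrho(\tau)^{N'}
\end{equation}
with finitely many points $\tau_i$ such that $\varrho(\tau_i)\leq\varrho(\tau)$, and with \emph{cost}
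\[
\sum_ic_i\big(\varrho(\tau_i)/\varrho(\tau)\big)^\nu\leq0.995.
\]
This suffices. Indeed, $A_X\coloneqq\sup_{\varrho\leq X}|F|_*\varrho^{-N'}$ is finite by Lemma~\ref{lem:exist}, which also bounds $F$ on the compact set. Since $N'\geq\nu$, we get $A_X\leq0.995A_X+C$ for every $X$.

By \eqref{lagrange},
\begin{equation}\label{top}
|F|_*(\tau)\ll\varrho(\tau)^{N+k-1}\qquad\text{for }y>1.
\end{equation}
The system \eqref{FE} is preserved if $F(\tau)$ and $h(\tau)$ are replaced by $\overline{F(-\bar\tau)}$ and $\overline{h(-\bar\tau)}$. Using this symmetry and $F=h+SF$, we may assume that $|\tau|<1$ and $x\geq0$. Write $\tau=1-1/t$ and $R\coloneqq|t-\frac12|$. Then
\[
\Rea t>\tfrac12,\qquad R\geq\tfrac12,\qquad \varrho(\tau)=\big(2R^2+\tfrac12\big)/\Ima t.
\]

\emph{The case $R<R_0$.} As $\varrho(\tau)\to\infty$, the point $t$ approaches the interval $[1,R_0+\frac12]$. Hence $\tau'\coloneqq-1/\tau=-1-1/(t-1)$ eventually satisfies $\Ima\tau'>1$ or $|\Rea\tau'|\geq x_0$. Now \eqref{goal} follows from \eqref{top} or from Lemma~\ref{lem:bulk}.

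\emph{The case $R\geq R_0$.} Let $m\coloneqq\lfloor\Rea t\rfloor$, so that $m\leq|t|\leq\varrho(\tau)$. Proposition~\ref{prop:mono} provides an identity $(1-\sigma)(u_1-W)=Z$. Summing it along the excursion gives
\begin{equation}\label{excursion}
u_1(t)=\mu^mu_1(t-m)+W(t)-\mu^mW(t-m)+\sum_{n=0}^{m-1}\mu^nZ(t-n).
\end{equation}
We have $0\leq\Rea(t-m)<1$ and $|t-m-\frac12|\leq R$. If $\Ima t\geq1$, then the point $1-1/(t-m)$ or its image under the inversion lies in $\mc F$. The first term is then $\ll\varrho(\tau)^N$. If $\Ima t<1$, its cost is at most $(3/(2R^2))^\nu<10^{-8}$.

Let $k=3$ and $W=u_1-u^\sharp$. The last sum in \eqref{excursion} involves only $h$, at points with $\varrho\ll\varrho(\tau)$, so it is $\ll\varrho(\tau)^{N+1}$. By \eqref{T3}, $W$ is a combination of size $531$ of the terms $s^nVu_1$ with $-5\leq n\leq3$ and $s^nVu_{\pm1/3}$ with $-2\leq n\leq3$. Let $t_*\in\{t,t-m\}$ and $\xi\coloneqq t_*-\frac12$. Then $|\xi|\leq R$ and $\Rea\xi\geq-\frac12$. By \eqref{rho},
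\[
9\Ima t\cdot\varrho\Big(a-\frac9{t_*-n}\Big)=
\begin{cases}
2|\xi-n-4|^2+40.5&\text{if $a=1$,}\\[1mm]
\frac{10}9\big|\xi+\frac12-n\mp2.7\big|^2+72.9&\text{if $a=\pm\frac13$.}
\end{cases}
\]
In the first line, $|\xi-n-4|^2\leq\max\big(R^2+56,(R+1)^2\big)\leq1.56R^2$. In the second line, the modulus is at most $R+5.2\leq1.52R$. Both expressions are therefore at most $3.6R^2$, so all these points have $\varrho\leq\varrho(\tau)/5$. Their cost is at most $2\cdot531\cdot5^{-9/2}<0.77$. This proves \eqref{goal}.

Let $k=4$. Choose $J$ with $4^J\leq R^{1/2}<4^{J+1}$. Then $J\geq2$ and $m\leq16^{J+1}$. We use Proposition~\ref{prop:mono}(ii) with $W=\sum W_j$ and $Z=Z_1+Z_2$. A term of level $j$ in \eqref{excursion}, external or not, is a value of $F$ or $h$ at a point $a-1/t'$ with $|a|\leq1$, $\Ima t'=4^{-j}\Ima t$ and $4^j|t'|\leq|t|+2\cdot4^J$. By \eqref{rho},
\[
\varrho(a-1/t')\leq\frac{2(|t'|+1)^2}{\Ima t'}\leq\frac{2\big(R+\frac12+3R^{1/2}\big)^2}{4^j\Ima t}\leq\frac43\cdot4^{-j}\varrho(\tau).
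\]
Hence the cost of the $W_j$ is at most $2\sum_{j\geq1}10^{4j}3^{-12j}<0.04$. The cost of $Z_1$ is at most $16^{J+1}10^{4J}(4/3)^{12}4^{-12J}<0.05$.

The external terms have total size at most $10^{4J}m\leq2R^{13/3}$. Those involving $h$ contribute $\ll\varrho(\tau)^{N+5}$. For the others we use $|u_0|_*(t')\leq|h|_*(t')+|F|_*(t')$. If $\Ima t'>1$, then \eqref{top} bounds their contribution by $C\varrho(\tau)^{N+8}$. If $\Ima t'\leq1$, then \eqref{lagrange} moves $t'$ to points of $\Sigma$, where $\varrho\leq3/\Ima t'\leq\varrho(\tau)/R$. The resulting coefficients sum to at most $2R^{13/3}\cdot11(1.2R)^3\leq R^8$, so the cost is at most $R^{-4}$. This proves \eqref{goal} for $k=4$.
\end{proof}

\section{Interpolation up to finite dimension}\label{sec:fredholm}

Let $\mathbf s$ be the space of families $(c_{j,n},\tilde c_{j,n})_{0\leq j<k,\,n\geq1}$ that decrease rapidly in $n$. Define
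\[
\Ev\colon\mc S\to\mathbf s,\qquad f\mapsto\Big(f^{(j)}\big(\sqrt{kn}\big),\ \widehat f^{(j)}\big(\sqrt{kn}\big)\Big)_{j,n}.
\]

\begin{thm}\label{thm:fredholm}
Suppose that $k=3$ and $d$ is even, or that $k=4$ and $d\geq1$. Then $\Ev$ has a finite-dimensional kernel $\mc N$ and a closed range of finite codimension. There is a continuous linear map $\mc I\colon\mathbf s\to\mc S$ such that $f-\mc I\Ev f\in\mc N$ for all $f\in\mc S$.

In particular, \eqref{formula} holds after adding $\dim\mc N$ terms $f(r_i)b_i$ with suitable radii $r_i$ and $b_i\in\mc S$. The series converges absolutely in every Schwartz seminorm.
\end{thm}

For the proof we correct the measurable solutions of Lemma~\ref{lem:exist} to holomorphic ones by solving a Cauchy--Riemann equation in $\mc A_w$. The scheme is that of the Cartan--Serre finiteness theorem. Part~(ii) of the next lemma adapts the classical fact that smoothing improves the growth of an automorphic function that has no constant term.

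\begin{lemma}\label{lem:cusp}
For every $N\geq0$ there is $N_1$ with the following property. Let $F$ be a locally bounded homogeneous solution such that $|F|_*$ is bounded on $\Sigma\cap\{y>1\}$.
\begin{enumerate}[{\rm (i)}]
\item In the resonant case, if $|u^\sharp|_*(t)\ll(\Ima t)^N$ for $|\Rea t|\leq1$ and $\Ima t\geq1$, then $F\in\mc M_w^{N_1}$.
\item In the non-resonant case, if $F$ is moderate, then $KF\in\mc M_w^{N_1}$. The same holds for $K'$ in weight $w-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Outside a compact set, every point of $\mc F$ with $y\leq1$ is, up to inversion, of the form $1-1/t$ with $0<\Rea t<1$ and $\Ima t\geq1$. By Theorem~B it suffices to bound $U$ there by a fixed power of $\Ima t$, and to have a similar bound on $\Sigma\cap\{y>1\}$. Note that $u_0=\bar\lambda F$ for every homogeneous solution.

(i) Let $\Phi(Y)$ be the supremum of $|U|_*$ over $|\Rea t|\leq1$, $1\leq\Ima t\leq Y$. The relations \eqref{Srel}--\eqref{T4} and the definition of $u^\sharp$ give $\Phi(Y)\leq C\Phi(Y/b^2)+O(Y^N)$ for $Y>b^2$, with an absolute constant $C$. Iteration yields the required bound.

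(ii) Here $k=4$, and we form $U$ and $u_0$ from $KF$. By \eqref{lagrange} and \eqref{smooth}, we have $|\partial_x^iKF|_*\ll_iy^3$ for $y\geq1$ and bounded $x$. Let $\Phi_i(Y)$ be the supremum of $|\partial_x^iU|_*$ over $|\Rea t|\leq i+1$, $1\leq\Ima t\leq Y$. Differentiate \eqref{system} $i$ times and use
\[
(1-\mu)u_1=(1-\sigma)u_1-\mu(1-s)u_1,\qquad\mu\neq1.
\]
This gives, for $Y>4$,
\[
\Phi_i(Y)\leq C\Phi_i(Y/4)+C\Phi_{i+1}(Y)+O_i(Y^3)
\]
with an absolute constant $C$. Since $F$ is moderate, \eqref{smooth} shows that $\Phi_i$ is bounded for large $i$. Fix $N_2\geq3$ with $4^{N_2}>C$. Descending induction on $i$ gives $\Phi_0(Y)\ll Y^{N_2}$.
\end{proof}

\begin{prop}\label{prop:dbar}
There is a bounded linear map $\mc R\colon\mc A_{w-2}\to\mc A_w$ such that $1-L\mc R$ is bounded and has finite rank.
\end{prop}

\begin{proof}
Call a bounded operator $P$ on $\mc A_{w-2}$ a \emph{reduction} if $1-P=L\mc R_P$ for some bounded $\mc R_P\colon\mc A_{w-2}\to\mc A_w$. Products of reductions are reductions, and $K'$ is one. More generally, if $\omega\mapsto E\in\mc A_w$ is bounded and linear, then
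\begin{equation}\label{reduction}
\omega\mapsto K'(\omega-LE)=\omega-L(Q\omega+KE)
\end{equation}
is a reduction. We construct a reduction with values in a single space $\mc M_{w-2}^{N_1}$.

For a function $\omega$ on $\{y>H\}$ that is $\ell$-periodic and grows polynomially, put
\[
\mc C\omega(\tau)\coloneqq\frac{2i}\ell\int_{\substack{0<\Rea z<\ell\\ \Ima z>H}}\frac{\omega(z)}{e^{2\pi i(\tau-z)/\ell}-1}\,\frac{dA(z)}{(\Ima z)^2}.
\]
The kernel is bounded away from its poles and decays exponentially as $\Ima(z-\tau)\to\infty$. Hence $\mc C\omega$ grows polynomially. Moreover $L\mc C\omega=\omega$ on $\{y>H\}$, and $\mc C$ commutes with real translations.

\emph{The cusp $\infty$.} For $\omega\in\mc A_{w-2}$ write $\omega=\sum_j\binom{k\tau/2}j\omega_j$ as in Lemma~\ref{lem:per}, and take $H=1$. Let $E$ be the homogeneous solution that equals $\sum_j\binom{k\tau/2}j\mc C\omega_j$ on $\mc F\cap\{y>1\}$ and vanishes on the rest of $\mc F$. By Theorem~B it depends boundedly on $\omega$. By \eqref{lagrange} it is given by the same expression on all of $\{y>1\}$, so $LE=\omega$ there. After applying \eqref{reduction} we may therefore assume that $\omega=0$ for $y>3$.

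\emph{The cusp $1$.} In the non-resonant case, Lemma~\ref{lem:cusp}(ii) shows that $K'\omega$ lies in a fixed space $\mc M_{w-2}^{N_1}$.

In the resonant case fix a large $H$. By Proposition~\ref{prop:mono}(i), the function $u^\sharp_\omega$ formed from $\omega$ is $\sigma$-invariant on $\{\Ima t>H\}$, and so it has period $8$ there. Then $\psi\coloneqq\mc Cu^\sharp_\omega$ is $\sigma$-invariant as well. We construct $E\in\mc A_w$ that vanishes for $y>1$ and satisfies $u_E^\sharp=\psi$ for $\Ima t>H$.

By Lemma~\ref{lem:exist} we may prescribe the function $u_1$ of $E$ freely on the half-strip $0<\Rea t<1$, $\Ima t>H$, and let $E$ vanish on the remaining part of $\mc F$. Expand $u_1-u^\sharp_E$ by \eqref{T3} or \eqref{T4}. By \eqref{rho}, its value at a point $t$ of the half-strip involves $E$ only at points with $\varrho\leq\frac12\varrho(1-1/t)$. By Lemma~\ref{lem:exist}, the condition $u^\sharp_E=\psi$ therefore determines $u_1$ successively on the sets $2^i\leq\varrho(1-1/t)<2^{i+1}$. The resulting $E$ is locally bounded. Since $u_E^\sharp$ and $\psi$ are both $\sigma$-invariant for $\Ima t>H$, they agree on this whole half-plane.

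By Lemma~\ref{lem:cusp}(i) and the closed graph theorem, $\omega\mapsto E$ is bounded. The operators $L$ and $K'$ commute with the formation of $u^\sharp$. Hence $K'(\omega-LE)$ vanishes for large $y$, and its function $u^\sharp$ vanishes for large $\Ima t$. By Lemma~\ref{lem:cusp}(i) with $N=0$, it lies in a fixed space $\mc M_{w-2}^{N_1}$.

\emph{Compactness.} In both cases we have a reduction with values in $\mc M_{w-2}^{N_1}$. By the closed graph theorem it is bounded into this space. Following it by $K'$, we obtain a reduction $P$ that maps into the Banach space $\mc B\coloneqq\mc A_{w-2}\cap\mc M_{w-2}^{N_1+1}$ and is compact on $\mc B$. By Riesz theory there is a bounded operator $Y$ on $\mc B$ such that $\Pi\coloneqq1-(1-P)Y$ has finite rank. Then $\mc R\coloneqq\mc R_P(1+YP)$ satisfies $1-L\mc R=\Pi P$.
\end{proof}

We now relate \eqref{FE} to interpolation. Let $w=d/2$, and let $S_\pm$ be the operator $S$ with $\lambda=\pm e^{\pi iw/2}$. The Gaussian $g_\tau(x)\coloneqq e^{\pi i\tau|x|^2}$ has Fourier transform $e^{\pi iw/2}\tau^{-w}g_{-1/\tau}$, and its Schwartz seminorms are bounded by powers of $\varrho(\tau)$.

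Expansion in Laguerre functions identifies $\mc S$ with the space of rapidly decreasing sequences. Thus both duals $\mc S'$ and $\mathbf s'$ are spaces of sequences of polynomial growth, and we regard them as increasing unions of weighted $\ell^\infty$-spaces. For $\xi\in\mc S'$ the function $G_\xi(\tau)\coloneqq\xi(g_\tau)$ is holomorphic, and $\xi\mapsto G_\xi\in\mc M_w$ is bounded. This map is injective, because the $\tau$-derivatives of $g_\tau$ at $i$ span the Laguerre functions.

For $c\in\mathbf s'$ put
\[
F_c^\pm(\tau)\coloneqq\sum_{n\geq1}\sum_{j<k}(c_{j,n}\mp\tilde c_{j,n})\,g_\tau^{(j)}\big(\sqrt{kn}\big).
\]
Here $g_\tau^{(j)}(r)$ is $e^{\pi i\tau r^2}$ times a polynomial in $\tau$ with leading term $(2\pi ir\tau)^j$. By Lemma~\ref{lem:per}, the map $c\mapsto(F_c^+,F_c^-)$ is therefore a bijection, with bounded inverse, onto the pairs of moderate holomorphic solutions of $(T-1)^kF=0$ with constant term zero. Let $\Ev^t\colon\mathbf s'\to\mc S'$ be the transpose of $\Ev$. Testing on Gaussians shows that
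\begin{equation}\label{dictionary}
\xi=\Ev^tc\quad\Longleftrightarrow\quad F_c^\pm-S_\pm F_c^\pm=G_\xi-S_\pm G_\xi\ \text{ for both signs.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:fredholm}]
Let $\xi\in\mc S'$, fix a sign, and put $h\coloneqq G_\xi-SG_\xi$. Let $F_0$ be the solution of \eqref{FE} that vanishes on $\mc F$. By Theorem~B it depends boundedly on $\xi$. Since $h$ is holomorphic, $KF_0$ solves \eqref{FE} too, and $\omega\coloneqq LKF_0$ lies in $\mc A_{w-2}$. Hence $F\coloneqq KF_0-\mc R\omega$ solves \eqref{FE}, and $LF=(1-L\mc R)\omega$.

By Proposition~\ref{prop:dbar}, finitely many bounded linear conditions on $\xi$ ensure that, for both signs, $F$ is holomorphic and has constant term zero. Let $\mc S_0'$ be the subspace they define, and choose a bounded projection of $\mc S'$ onto it. By \eqref{dictionary} we obtain a bounded map $B\colon\mc S'\to\mathbf s'$ with $\Ev^tB\xi=\xi$ on $\mc S'_0$.

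Boundedness implies that for every $N$ there is $N_1$ such that the matrix entry of $B$ belonging to the $m$-th Laguerre function and the $n$-th node is $\ll n^{N_1}(1+m)^{-N}$. Thus $B$ is the transpose of a continuous map $\mc I_0\colon\mathbf s\to\mc S$, and $1-\mc I_0\Ev$ has finite rank. In particular $\mc W\coloneqq\ker(\mc I_0\Ev)$ has finite dimension, and so does $\mc N\subseteq\mc W$.

As $\mc I_0\Ev$ is a finite-rank perturbation of the identity, there is a continuous operator $Y$ on $\mc S$ with $Y\mc I_0\Ev=1-\Pi$, where $\Pi$ is a projection onto $\mc W$. Choose a continuous linear map $D\colon\mathbf s\to\mc W$ with $f-D\Ev f\in\mc N$ for $f\in\mc W$, and put
\[
\mc I\coloneqq Y\mc I_0+D(1-\Ev Y\mc I_0).
\]
Then $f-\mc I\Ev f=\Pi f-D\Ev\Pi f\in\mc N$ for all $f\in\mc S$.

It follows that $\Ev\mc I$ is a continuous projection onto the range of $\Ev$, so this range is closed. By \eqref{dictionary}, its annihilator is isomorphic to $\mc H_+\oplus\mc H_-$, where $\mc H_\pm$ is the space of holomorphic $F\in\mc A_w$ for $S_\pm$ with constant term zero.

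We claim that $\mc H_\pm$ lies in a single space $\mc M_w^{N_1}$. Each $F\in\mc H_\pm$ decays exponentially in $\Sigma$ and satisfies $KF=F$. In the non-resonant case Lemma~\ref{lem:cusp}(ii) applies. In the resonant case, the only possible external terms are translates of $u_0$ and $Vu_0$, which are annihilated by $(1-s^8)^4$. Hence $(1-s^8)^5u^\sharp=0$. Lemma~\ref{lem:per} gives $u^\sharp(t)\ll(\Ima t)^4$ for $|\Rea t|\leq1$, $\Ima t\geq1$, and Lemma~\ref{lem:cusp}(i) applies.

So $\mc H_\pm$ is complete for both $\|\cdot\|_{N_1}$ and $\|\cdot\|_{N_1+1}$, and these norms are equivalent on it. By Montel's theorem the unit ball of the first norm is compact for the second. Hence $\mc H_\pm$ has finite dimension, and the range of $\Ev$ has finite codimension.

Finally, choose radii $r_i$ and a basis $(b_i)$ of $\mc N$ with $b_i(r_j)=\delta_{ij}$, and put $\mc I_1c\coloneqq\mc Ic-\sum_i(\mc Ic)(r_i)b_i$. Then
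\[
f=\mc I_1\Ev f+\sum_if(r_i)b_i.
\]
Let $a_{j,n}$ and $\tilde a_{j,n}$ be the images under $\mc I_1$ of the standard unit vectors of $\mathbf s$. The expansion of $\Ev f$ in these vectors converges absolutely in $\mathbf s$, which gives the last assertion.
\end{proof}

\section{Proofs of Theorem~A and Corollary~C}\label{sec:A}

By Theorem~\ref{thm:fredholm}, Theorem~A follows from the next statement.

\begin{thm}\label{thm:unique}
For $k$ and $d$ as in Theorem~A we have $\mc N=0$.
\end{thm}

\begin{proof}
The hypothesis on $d$ gives $w/2>\nu+1$. Consider the Bergman projection
\[
\mc PF(\tau)\coloneqq\frac{w-1}{4\pi}\int_\h F(z)\Big(\frac{\tau-\bar z}{2i}\Big)^{-w}(\Ima z)^{w-2}\,dA(z).
\]
With respect to $|\cdot|_*$ and hyperbolic area, its kernel is $\ll e^{-wd_\h(\tau,z)/2}$. Further, $\varrho(z)\leq e^{d_\h(\tau,z)}\varrho(\tau)$, and a hyperbolic disc of radius $r$ has area $\ll e^r$. Hence the integral converges absolutely for $F\in\mc M_w^\nu$, and $\mc PF$ is a holomorphic element of $\mc M_w^\nu$. The operator $\mc P$ commutes with $S$ and $T$. It fixes every holomorphic function for which the integral converges absolutely; see \cite[Chapter~1]{HKZ} for the disc model.

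Let $r>0$, and let $\xi\in\mc S'$ be evaluation at radius $r$. Then $|G_\xi|_*=y^{w/2}e^{-\pi r^2y}$ is bounded. Fix a sign, so that $h\coloneqq G_\xi-SG_\xi$ lies in $\mc M_w^0$. By Theorem~B with $N=0$, the solution $F_0$ of \eqref{FE} that vanishes on $\mc F$ lies in $\mc M_w^\nu$. Since $\mc Ph=h$, the function $F\coloneqq\mc PF_0$ is a moderate holomorphic solution of \eqref{FE}.

By dominated convergence, $F(iy)\to0$ as $y\to\infty$, so the constant term of $F$ is zero. By \eqref{dictionary}, $\xi$ lies in the range of $\Ev^t$. Thus every $f\in\mc N$ vanishes at every radius $r>0$.
\end{proof}

\begin{proof}[Proof of Corollary~C]
We use the reduction to radial functions from \cite[Section~2]{Stoller}. For a homogeneous harmonic polynomial $P$ of degree $m$, put
\[
f_P(r)\coloneqq r^{-m}\int_{|\zeta|=1}f(r\zeta)P(\zeta)\,d\zeta.
\]
This is a radial Schwartz function on $\R^{d+2m}$, and by Bochner's identity its Fourier transform there is $i^m(\widehat f\,)_P$. Both functions vanish to order $k$ at all radii $\sqrt{kn}$, $n\geq1$. Theorem~\ref{thm:unique} in dimension $d+2m$ gives $f_P=0$. Since the spherical harmonics are complete, $f=0$.
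\end{proof}

\end{document}
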